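\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{\bf Flexibility and Rigidity for the Complex Monge--Amp\`ere Equation on Compact K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
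We study the equation $(\om+dd^c\vp)^n=e^{\kappa\vp}\Omega$ on a compact K\"ahler manifold of dimension $n\ge2$, without assuming that $\om+dd^c\vp$ is positive. Its left side is a well-defined distribution when $\vp\in C^{1,\alpha}$ and $\alpha>1-\frac2n$. We prove that for $1-\frac2n<\alpha<\frac{n-1}{n+1}$, every smooth function satisfying the necessary integral condition is a limit of $C^{1,\alpha}$ solutions, in $C^s$ for each $s<2-\frac2n$. In this range Calabi's uniqueness theorem therefore fails, and the K\"ahler--Einstein equation has solutions on every Fano manifold. For $\alpha>\frac{n}{n+1}$ we prove, in contrast, that Futaki's obstruction remains valid and that solutions are not dense in $C^1$. The construction is a Newton--Nash iteration. The Newton step replaces the error by a semipositive form of rank at most one, and the Nash step cancels that form with waves whose frequencies are all comparable.
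\end{abstract}

\noindent\textbf{Keywords:} complex Monge--Amp\`ere equation, very weak solutions, convex integration, Futaki invariant

\tableofcontents

\section{Introduction}

\subsection{The problem and main results}

Let $(X,\om)$ be a compact connected K\"ahler manifold of complex dimension $n\ge2$, let $\Omega$ be a smooth positive volume form, and let $\kappa\in\R$. We consider the equation
\begin{equation}\label{MA}
\om_\vp^n=e^{\kappa\vp}\Omega,\qquad \om_\vp:=\om+dd^c\vp,\quad dd^c:=i\pa\db,
\end{equation}
for a real function $\vp$. Every solution satisfies
\begin{equation}\label{mass}
\int_Xe^{\kappa\vp}\Omega=\int_X\om^n.
\end{equation}
Three cases are classical.
\begin{enumerate}
\item[(1)] For $\kappa=0$, \eqref{MA} is the Calabi--Yau equation. If \eqref{mass} holds, it has a smooth solution \cite{Yau}, which is unique up to a constant \cite{Cal}.
\item[(2)] For $\kappa>0$ there is exactly one smooth solution \cite{Aub,Yau}. This case gives the K\"ahler--Einstein metrics of negative Ricci curvature.
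\item[(3)] Let $X$ be Fano, $\om\in2\pi c_1(X)$ and $\kappa=-1$, and choose $\Omega$ with $-dd^c\log\Omega=\om$. Then \eqref{MA} is the K\"ahler--Einstein equation $\operatorname{Ric}\om_\vp=\om_\vp$. It has no smooth solution if the Futaki invariant of $X$ is nonzero \cite{Fut}, as happens for the blow-up of $\mathbb P^n$ at a point.
\end{enumerate}

Positivity of $\om_\vp$ need not be assumed in these statements. For a $C^2$ solution, $\om_\vp$ is positive at a minimum of $\vp$ and is nowhere degenerate, so it is positive everywhere. Below $C^2$ the usual theory imposes positivity in order to define the equation. For moderately regular functions, however, the equation has a meaning without it.

Let $\vp\in C^{1,\alpha}$ with $1-\frac2n<\alpha<1$. If smooth functions $\vp_j$ converge to $\vp$ in $C^{1,a}$ for some $a>1-\frac2n$, then $\om_{\vp_j}^n$ converges to a distribution that depends only on $\vp$ (Section \ref{sec-multi}). We denote this distribution by $\om_\vp^n$, and we call $\vp$ a \emph{very weak solution} if \eqref{MA} holds in this sense.

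\begin{prob}
Do the classical uniqueness and non-existence theorems for \eqref{MA} hold for very weak solutions of class $C^{1,\alpha}$?
\end{prob}

For the real equation $\det\nabla^2v=f$ in the plane, the corresponding question is closely related to the Nash--Kuiper theorem \cite{Nash,CDS}. Lewicka and Pakzad \cite{LP} proved that very weak solutions are dense in $C^0$ for $\alpha<\frac17$, and obtained rigidity for $\alpha>\frac23$. The exponent $\frac17$ was raised to $\frac15$ by Cao and Sz\'ekelyhidi \cite{CS}, and to $\frac13$ by Cao, Hirsch and Inauen \cite{CHI1}. In higher dimensions, flexibility has been proved for equations that are quadratic in the Hessian. These include the Monge--Amp\`ere system \cite{Lew,Ina} and the $2$-Hessian equation \cite{LQ}.

The closest earlier work is that of Dinew and Myga \cite{DM}. They construct very weak solutions of the complex $2$-Hessian equation in domains of $\C^n$, which for $n=2$ is the complex Monge--Amp\`ere equation. They also observe that the first order formulation used in the quadratic case seems to have no analogue for the determinant when $n\ge3$. We know of no earlier flexibility result for \eqref{MA} with $n\ge3$, or on general compact K\"ahler surfaces.

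Our main result covers all compact K\"ahler manifolds of dimension at least two.

\begin{thm}\label{thm-flex}
Let
\[
1-\frac2n<\alpha<\frac{n-1}{n+1},\qquad 0\le s<2-\frac2n .
\]
For every $\vp_0\in C^\infty(X,\R)$ satisfying \eqref{mass} and every $\ep_0>0$, there is a very weak solution $\vp\in C^{1,\alpha}(X)$ of \eqref{MA} with $\|\vp-\vp_0\|_{C^s}<\ep_0$.
\end{thm}

The interval for $\alpha$ is never empty, because $\frac{n-1}{n+1}=1-\frac2{n+1}$. If $\kappa\ne0$, any smooth function satisfies \eqref{mass} after a constant is added. The following consequences are thus immediate.

\begin{cor}\label{cor-flex}
Let $1-\frac2n<\alpha<\frac{n-1}{n+1}$.
\begin{enumerate}
\item[(a)] On every Fano manifold of dimension $n\ge2$, the K\"ahler--Einstein equation has infinitely many very weak solutions of class $C^{1,\alpha}$.
\item[(b)] If $\int_X\Omega=\int_X\om^n$, the very weak $C^{1,\alpha}$ solutions of $\om_\vp^n=\Omega$ are dense in $C^0(X)$. If $n\ge3$, they are dense in $C^1(X)$.
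\end{enumerate}
\end{cor}

Statement (a) and the density in $C^1$ both fail at higher regularity.

\begin{thm}\label{thm-rigid}
Let $\frac n{n+1}<\alpha<1$.
\begin{enumerate}
\item[(a)] If the K\"ahler--Einstein equation on a Fano manifold has a very weak solution of class $C^{1,\alpha}$, then the Futaki invariant of the manifold vanishes.
\item[(b)] Let $\vp_*$ be smooth with $\om_{\vp_*}>0$. If $\vp_*$ is a $C^1$ limit of very weak $C^{1,\alpha}$ solutions of \eqref{MA}, then $\vp_*$ solves \eqref{MA}.
\end{enumerate}
\end{thm}

No uniform bound on the $C^{1,\alpha}$ norms is assumed in (b).

\subsection{Related methods, difficulties, and new ideas}

We write the error of an approximate solution as $dd^cS$, where $S$ is a real $(n-1,n-1)$-form. A perturbation $w$ acts on $S$ mainly through $w(dd^cw)^{n-1}$. If $w$ oscillates only in the directions transverse to a complex line, the average of this term has rank one. There are three difficulties.

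\begin{enumerate}
\item \emph{Several directions.} A general $S$ is a sum of several forms of rank one. The corresponding waves interact strongly where they overlap, and adding them one after another lowers the H\"older exponent. For the Euler equations in the plane, Giri and Radu \cite{GR}, building on \cite{CL}, let different directions act at different times and removed the resulting error by a Newton step. We adapt their idea, with a Morse function in the role of time. The result is a single vector field $E$, whose direction rotates rapidly along the Morse function, and whose rank one form represents the whole error up to a small remainder. The critical points of the Morse function are handled by changing $S$ within the kernel of $dd^c$.

\item \emph{Non-integrability.} The field $E$ may vanish, and it is in general not tangent to complex curves. There are thus no phase functions adapted to it. We freeze $E$ on small overlapping cells and use pluriharmonic phases on each cell. Interactions between cells contain a holomorphic determinant and its conjugate, and both are small. This gives errors of second order in the cell size, which is needed to reach $\frac{n-1}{n+1}$ for all $n\ge2$.

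\item \emph{No degree.} Rigidity for the real equation rests on the Brouwer degree of the gradient map \cite{CDS,LP}. The complex Monge--Amp\`ere operator does not compute a degree. We use instead that it is the pull-back of a holomorphic volume form on the twisted cotangent bundle considered in \cite{Don}.
\end{enumerate}

The iteration has a fixed frequency ratio, as in \cite{CDS}. Repeated integration by parts modulo the kernel of the linear operator, which appears in Section \ref{sec-alg}, was used for isometric immersions in \cite{CHI2}. The threshold $2-\frac2n$ for the distributional determinant is due to Baer and Jerison \cite{BJ} in the real case.

\subsection{Further remarks}

The range of $s$ in Theorem \ref{thm-flex} is optimal up to the endpoint. Indeed, by \eqref{cont} below, a smooth function that is a $C^s$ limit of solutions for some $s>2-\frac2n$ is itself a solution.

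The number $\frac{n-1}{n+1}$ is the analogue of Onsager's exponent $\frac13$. Above it, Lemma \ref{lem-multi} allows one to test the equation with $\vp$ itself. We do not claim that it is the limit of flexibility, and our results leave the interval $\frac{n-1}{n+1}\le\alpha\le\frac n{n+1}$ open.

The solutions in Corollary \ref{cor-flex}(a) are potentials with no sign condition on $\om_\vp$. They should not be confused with the weak K\"ahler--Einstein metrics of pluripotential theory.

\subsection{Notations}

\begin{enumerate}
\item \textbf{Norms.} $\|\cdot\|_s$ is the $C^s$ norm, so that $C^{1,\alpha}$ has norm $\|\cdot\|_{1+\alpha}$. Lengths and covariant derivatives are taken with respect to $\om$.
\item \textbf{Constants.} $a\lesssim b$ means $a\le Cb$, where $C$ is independent of all frequency and amplitude parameters and of the stage of the iteration. We write $a\asymp b$ if $a\lesssim b\lesssim a$.
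\item \textbf{Equivalence.} For complex $(n-1,n-1)$-forms, $F\equiv F'$ means $dd^cF=dd^cF'$. Forms that are $\pa$-exact or $\db$-exact are equivalent to zero. Since $dd^c$ is real, we may take real parts in an equivalence.
\item \textbf{Vector fields.} All vector fields are of type $(1,0)$ unless they carry a bar, and $\iota$ denotes contraction.
\end{enumerate}

\section{Inductive bounds and the proof of the main theorem}\label{sec-ind}

\subsection{The relaxed equation and the inductive bounds}

We construct smooth real functions $\vp_q$ and smooth real $(n-1,n-1)$-forms $S_q$ with
\begin{equation}\label{relax}
\om_{\vp_q}^n-e^{\kappa\vp_q}\Omega=dd^cS_q .
\end{equation}
Given $A,M,\delta_0,\la_0\ge1$, set
\begin{equation}\label{param}
\la_q=\la_0M^{q(n+1)/2},\qquad \delta_q=\delta_0\Big(\frac AM\Big)^q,\qquad
H_q=(M\delta_q\la_q^2)^{1/n}=H_0\,(A^{1/n}M)^q .
\end{equation}
The inductive bounds are
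\begin{equation}\label{ind}
\|\om_{\vp_q}\|_j\le H_q\la_q^j,\qquad \|S_q\|_j\le\delta_q\la_q^j,\qquad j=0,1,2.
\end{equation}

\begin{prop}\label{prop-main}
For every $L\ge1$ there are $A,\la_*\ge1$, depending only on $X,\om,\Omega,\kappa$ and $L$, with the following property. Suppose that $M\ge2A$, $\la_0\ge\la_*$ and $H_0\ge\delta_0\ge1$. If $(\vp_q,S_q)$ satisfies \eqref{relax}, \eqref{ind} and $\|\vp_q\|_0\le L$, then there is a pair $(\vp_{q+1},S_{q+1})$ satisfying \eqref{relax} and \eqref{ind} at stage $q+1$, with
\begin{equation}\label{incr}
\|\vp_{q+1}-\vp_q\|_j\le H_{q+1}\la_{q+1}^{j-2},\qquad j=0,1,2.
\end{equation}
\end{prop}

\subsection{The proof of Theorem \ref{thm-flex}}

Let $L=\|\vp_0\|_0+1$ and take $A,\la_*$ from Proposition \ref{prop-main}. The assumption on $\alpha$ says that $(1-\alpha)\frac{n+1}2>1$. We can therefore fix $M\ge2A$ such that
\begin{equation}\label{Mchoice}
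A^{1/n}M^{1-(1-\alpha)(n+1)/2}\le\tfrac12 .
\end{equation}
By \eqref{mass}, the Poisson equation $dd^cu\wedge\om^{n-1}=\om_{\vp_0}^n-e^{\kappa\vp_0}\Omega$ has a smooth solution. Put $S_0=u\,\om^{n-1}$ and $\delta_0=\max\{1,\|S_0\|_2\}$. For large $\la_0\ge\la_*$ we have $H_0\ge\max\{\delta_0,\|\om_{\vp_0}\|_2\}$, so the hypotheses of the proposition hold for $q=0$.

As long as the proposition applies, \eqref{incr}, interpolation and \eqref{Mchoice} give
\begin{equation}\label{sum}
\|\vp_{q+1}-\vp_q\|_t\lesssim H_{q+1}\la_{q+1}^{t-2}\le2^{-q-1}(M\delta_0)^{1/n}\la_0^{t-2+2/n},\qquad0\le t\le1+\alpha .
\end{equation}
For $t=0$ and $t=s$ the power of $\la_0$ is negative. We fix $\la_0$ so large that, for these two values of $t$, the bounds \eqref{sum} add up to less than $\min\{1,\ep_0\}$. Then $\|\vp_q\|_0\le L$ at every stage, and the iteration continues indefinitely.

By \eqref{sum}, $\vp_q$ converges in $C^{1,\alpha}$ to a function $\vp$ with $\|\vp-\vp_0\|_s<\ep_0$. Since $S_q\to0$ uniformly, we may pass to the limit in \eqref{relax}. Hence $\vp$ is a very weak solution. \qed

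\subsection{Outline of one stage}

One stage uses the frequencies $\la=\la_q$, $\mu=M^{1/2}\la_q$ and $N=\la_{q+1}$. The Newton step replaces $S_q$ by a form of rank at most one that oscillates at frequency $\mu$. Its relative error is $(\la/\mu)^2=M^{-1}$. The Nash step cancels this form by a function $w$ of frequency $N$, with relative error $\mu/N\le M^{-1}$.

The Hessian of $w$ has size $(\delta_qN^2)^{1/n}=MH_q$. The terms that contain both $w$ and $\om_{\vp_q}$ thus also have relative size $M^{-1}$. Up to constants, the Hessian grows by the factor $M$ while the frequency grows by $M^{(n+1)/2}$. This accounts for the exponent $1-\frac2{n+1}$.

\section{An algebraic lemma and oscillatory forms}\label{sec-alg}

\subsection{Forms of bidegree \texorpdfstring{$(n-1,n-1)$}{(n-1,n-1)}}

For an $(n-1,n-1)$-form $F$, a $(1,0)$-covector $\xi$ and vectors $E,E'$, define the number $F\langle\xi\rangle$ and the form $[E,E']$ by
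\[
i\xi\wedge\bar\xi\wedge F=F\langle\xi\rangle\,\om^n,\qquad [E,E']=-i\,\iota_{\bar E'}\iota_E\,\om^n .
\]
The bracket is linear in $E$ and conjugate linear in $E'$. It satisfies
\[
\overline{[E,E']}=[E',E],\qquad [E,E']\langle\xi\rangle=\xi(E)\overline{\xi(E')} .
\]
We identify $(n-1,n-1)$-forms with endomorphisms of $T^{1,0}X$ by sending $[E,E']$ to $\langle\,\cdot\,,E'\rangle E$. Real forms correspond to self-adjoint endomorphisms, and $F\langle\xi\rangle$ is the associated quadratic form.

Let $\Phi$ be a real function with $d\Phi\neq0$, and let $\nu$ be the vector field of least length with $\pa\Phi(\nu)=1$. Define the first order operator
\begin{equation}\label{defD}
D_\Phi F=\pa(\iota_\nu F)+\db\big(\iota_{\bar\nu}\iota_\nu(\pa\Phi\wedge F)\big).
\end{equation}
Note that $D_{t\Phi}=t^{-1}D_\Phi$ for real constants $t\ne0$.

\begin{lem}\label{lem-alg}
If $F$ has compact support in an open set where $\Phi$ is smooth and $d\Phi\ne0$, then
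\[
e^{i\Phi}F\equiv e^{i\Phi}\big(F\langle\pa\Phi\rangle\,[\nu,\nu]+iD_\Phi F\big).
\]
\end{lem}

\begin{proof}
Put $\xi=\pa\Phi$, $F'=\iota_\nu F$ and $F''=\iota_{\bar\nu}\iota_\nu(\xi\wedge F)$. Since $\xi(\nu)=1$, we have $F=\xi\wedge F'+\iota_\nu(\xi\wedge F)$. We apply the same identity with $\bar\xi,\bar\nu$ to the last term. As $\bar\xi(\nu)=0$, this gives
\[
F=\xi\wedge F'+\bar\xi\wedge F''+\iota_{\bar\nu}\iota_\nu(\xi\wedge\bar\xi\wedge F)
=\xi\wedge F'+\bar\xi\wedge F''+F\langle\xi\rangle[\nu,\nu].
\]
The relation $\pa(e^{i\Phi}F')\equiv0$ says that $e^{i\Phi}\xi\wedge F'\equiv ie^{i\Phi}\pa F'$. In the same way, $e^{i\Phi}\bar\xi\wedge F''\equiv ie^{i\Phi}\db F''$.
\end{proof}

\subsection{Reduction of oscillatory forms}

Let $0<\ell\le1$, $N\ge\ell^{-1}$ and $\ep=(N\ell)^{-1}$, and let $K\subset X$ be compact. For a number $a\ge0$ we write
\begin{equation}\label{classO}
F\in\cO(a)\quad\text{if}\quad|\nabla^jF|\le C_j\,a\,\ell^{-j}\ \text{ on $K$ for all $j\ge0$.}
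\end{equation}

\begin{lem}\label{lem-osc}
Let $\Phi$ be real and smooth near $K$, with $\pa\Phi\in\cO(N)$ and $|\pa\Phi|\gtrsim N$ on $K$. Let $F$ be a smooth $(n-1,n-1)$-form supported in $K$ such that
\begin{equation}\label{osc-hyp}
F\in\cO(1),\qquad e^{-i\Phi}dd^c(e^{i\Phi}F)\in\cO(\ep^2N^2).
\end{equation}
Then $e^{i\Phi}F\equiv R$, where $R$ is supported in $K$ and $\|R\|_j\lesssim\ep^2N^j$ for all $j$.
\end{lem}

\begin{proof}
Suppose that $F\in\cO(a)$ satisfies the second condition in \eqref{osc-hyp}. By the product rule,
\[
e^{-i\Phi}dd^c(e^{i\Phi}F)+F\langle\pa\Phi\rangle\,\om^n\in\cO(aN\ell^{-1})=\cO(a\ep N^2).
\]
Hence $F\langle\pa\Phi\rangle\in\cO((\ep^2+a\ep)N^2)$. Since $\nu\in\cO(N^{-1})$, we also have $D_\Phi F\in\cO(a\ep)$. Lemma \ref{lem-alg} now gives $e^{i\Phi}F\equiv e^{i\Phi}F_1$, where $F_1\in\cO(\ep^2+a\ep)$ is supported in $K$.

By this equivalence, $F_1$ again satisfies the second condition in \eqref{osc-hyp}. We apply the argument with $a=1$ and then with $a=\ep$. This gives $e^{i\Phi}F\equiv e^{i\Phi}F_2$ with $F_2\in\cO(\ep^2)$, and we take $R=e^{i\Phi}F_2$.
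\end{proof}

\section{A multilinear estimate}\label{sec-multi}

\begin{lem}\label{lem-multi}
Let $1\le k\le n$, and let $s_0,\dots,s_k\in(0,2)$ satisfy $\sum_i(2-s_i)<2$. Then for smooth functions $u_i$,
\[
\Big|\int_Xu_0\,dd^cu_1\wedge\dots\wedge dd^cu_k\wedge\om^{n-k}\Big|\lesssim\prod_{i=0}^k\|u_i\|_{s_i}.
\]
\end{lem}

\begin{proof}
By Stokes' theorem the integral is symmetric in $u_0,\dots,u_k$. We may assume that $\|u_i\|_{s_i}=1$. Taking differences of the mollifications at the scales $2^{-l}$ (Appendix \ref{app}), we write $u_i=\sum_{l\ge0}u_{i,l}$ with
\[
\|u_{i,l}\|_0\lesssim2^{-ls_i},\qquad\|u_{i,l}\|_2\lesssim2^{l(2-s_i)}.
\]
Consider the terms in which the largest index equals $l$ and belongs to $u_m$. By symmetry we may leave $u_{m,l}$ undifferentiated. The sum of these terms is then bounded by a constant times
\[
2^{-ls_m}\prod_{i\ne m}\sum_{l_i\le l}2^{l_i(2-s_i)}\lesssim2^{l(\sum_i(2-s_i)-2)} .
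\]
This is summable in $l$.
\end{proof}

Let $0<a<1$ and $n(1-a)<\gamma<2$. Expanding the $n$-th powers, we obtain for smooth $u,\vp,\vp'$
\begin{equation}\label{cont}
\Big|\int_Xu\,(\om_\vp^n-\om_{\vp'}^n)\Big|\lesssim\|u\|_\gamma\,\|\vp-\vp'\|_{1+a}\,\big(1+\|\vp\|_{1+a}+\|\vp'\|_{1+a}\big)^{n-1}.
\end{equation}
Such a $\gamma$ exists exactly when $a>1-\frac2n$. The mollifications of a $C^{1,\alpha}$ function converge in $C^{1,a}$ for each $a<\alpha$. Thus \eqref{cont} justifies the definition of very weak solutions.

\section{The Newton step}\label{sec-newton}

\begin{prop}\label{prop-newton}
There is $\la_*\ge1$, depending only on $(X,\om)$, with the following property. Let $\la_*\le\la\le\mu$, and let $S$ be a smooth real $(n-1,n-1)$-form with $\|S\|_j\le\la^j$ for $j\le2$. Then there are a smooth vector field $E$ and a smooth real form $R$ such that
\[
[E,E]\equiv S+R,\qquad\|E\|_j\lesssim\mu^j,\qquad\|R\|_j\lesssim\la^2\mu^{j-2},\qquad j=0,1,2.
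\]
\end{prop}

In this section, a form is called \emph{negligible} if it obeys the bounds stated for $R$.

\subsection{Set up of the Newton step}

Fix a Morse function $f$ on $X$, and let $\mathcal C$ be its finite set of critical points.

\emph{The phase.} In Morse coordinates $y$ at $p\in\mathcal C$ we have $f=f(p)+\mathfrak q(y)$ for $|y|\le r_1$, where $\mathfrak q$ is a nondegenerate quadratic form. Choose a smooth function $g$ on $[0,r_1]$ with $g'>0$, $g(r)=r$ near $0$, and $g(r)=r^2$ near $r_1$. Define
\[
\psi=f(p)+g(|y|)\,\mathfrak q(y/|y|)
\]
in these balls, and $\psi=f$ elsewhere. On the unit sphere, $\mathfrak q$ and its tangential gradient have no common zero. Hence $|d\psi|\asymp1$ on $X\setminus\mathcal C$. Near $p$, the function $\psi-f(p)$ is homogeneous of degree one in $y$.

\emph{A locally flat metric.} Choose holomorphic coordinates $z$ at each $p\in\mathcal C$ such that $\om=dd^c(|z|^2+O(|z|^3))$. We cut off the cubic remainder at a small fixed scale. This gives a K\"ahler form $\om_\flat$ on $X$ that equals $dd^c|z|^2$ on disjoint balls $U_p=\{|z|<r_0\}$, with $r_0\le1$. Set $\la_*=5/r_0$. We also fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

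\emph{Weights.} Let $d=|z|$ on each $U_p$, and $d=r_0$ elsewhere. Put
\[
\varrho=\min\{1,\la d\},\qquad\Lambda=\la/\varrho=\max\{\la,d^{-1}\},\qquad X_\mu=\{d>\mu^{-1}\}.
\]
On $X_\mu$ we have $\Lambda\le\mu$. For a positive weight $a$ and $k\in\{0,1,2\}$, we write
\[
F\in\cO_k(a)\quad\text{if}\quad|\nabla^jF|\le C_j\,a\,\Lambda^{\min\{j,k\}}\mu^{\max\{j-k,0\}}\ \text{ on $X_\mu$ for all $j\ge0$.}
\]
These classes satisfy $\cO_k(a)\cO_k(b)\subset\cO_k(ab)$. For $k\ge1$ they also satisfy $\cO_k(a)\subset\cO_{k-1}(a)$ and $\nabla\cO_k(a)\subset\cO_{k-1}(a\Lambda)$.

Since $|\nabla^j\psi|\lesssim d^{1-j}$ for $j\ge1$, both $\pa\psi$ and the associated field $\nu$ lie in $\cO_2(1)$. Consequently
\begin{equation}\label{Dmap}
D_\psi:\cO_k(a)\to\cO_{k-1}(a\Lambda)\quad(k=1,2),\qquad e^{im\mu\psi}\in\cO_0(1)\quad\text{for each fixed }m\in\Z .
\end{equation}

\subsection{Preparation of the error}

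Let $S_1$ be the mollification of $S$ at scale $\mu^{-1}$. By \eqref{moll}, $S-S_1$ is negligible, and $S_1$ obeys
\begin{equation}\label{twogood}
\|S_1\|_j\lesssim\la^{\min\{j,2\}}\mu^{\max\{j-2,0\}},\qquad j\ge0 .
\end{equation}

We next remove the $1$-jet of $S_1$ at each $p\in\mathcal C$. Since $S_1$ is real, its first order Taylor polynomial in the coordinates $z$ can be written as $T_p+\overline{T_p}$, where the coefficients of $T_p$ are affine holomorphic functions. The form $T_p$ has antiholomorphic degree $n-1\ge1$. Therefore $T_p=\db B_p$, where $B_p$ is $\frac1{n-1}$ times the contraction of $T_p$ with $\sum_j\bar z_j\,\pa/\pa\bar z_j$. Define
\[
S_2=S_1-2\Re\sum_{p\in\mathcal C}\db\big(\chi(\la|z|)B_p\big).
\]
On $\{|z|\le2/\la\}$ we have $|\nabla^jB_p|\lesssim\la^{j-1}$. So $S_2$ also obeys \eqref{twogood}. Moreover $S_2\equiv S_1$, and $S_2$ and $\nabla S_2$ vanish on $\mathcal C$. In particular $|S_2|\lesssim\varrho^2$.

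We now add a closed form to gain positivity. Let $\Psi$ be smooth and convex on $[0,\infty)$, with $\Psi(t)=t^2$ near $0$ and $\Psi'(t)=1$ for $t\ge1$. Put
\[
\om^{(\la)}=\la^{-2}dd^c\big(\Psi(\la^2|z|^2)\big)\ \text{ on each }U_p,\qquad\om^{(\la)}=\om_\flat\ \text{ elsewhere}.
\]
This form is smooth and closed, its $C^j$ norm is $\lesssim\la^j$, and $\om^{(\la)}\asymp\varrho^2\om_\flat$. For a large fixed constant $C_0$, set
\[
\tilde S=S_2+C_0\,\om^{(\la)}\wedge\om_\flat^{n-2}.
\]
Then $\tilde S$ obeys \eqref{twogood}, and $\tilde S$ and $\nabla\tilde S$ vanish on $\mathcal C$. By Taylor's theorem and the choice of $C_0$,
\begin{equation}\label{Stilde}
\tilde S\equiv S_1,\qquad\tilde S\in\cO_2(\varrho^2),\qquad\tilde S\langle\xi\rangle\asymp\varrho^2|\xi|^2\ \text{ for all }\xi .
\end{equation}

\subsection{Construction of the vector field}

Using local orthonormal frames and a quadratic partition of unity, fix smooth vector fields $Y_1,\dots,Y_J$ with $\sum_j[Y_j,Y_j]=\operatorname{Id}$. On $X\setminus\mathcal C$ put $V_j=\tilde S^{1/2}Y_j$, so that $\sum_j[V_j,V_j]=\tilde S$. At a matrix with eigenvalues comparable to $\varrho^2$, the $k$-th derivative of the square root is $O(\varrho^{1-2k})$. So \eqref{Stilde} and the chain rule give $V_j\in\cO_2(\varrho)$.

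Define
\[
\sigma=\sum_j|V_j\psi|^2=\tilde S\langle\pa\psi\rangle\asymp\varrho^2,\qquad u_j=\frac{V_j\psi}{\sqrt\sigma},\qquad
E_0=\sum_j\bar u_jV_j,\qquad E_j=V_j-u_jE_0 .
\]
The fields $E_0,\dots,E_J$ lie in $\cO_2(\varrho)$. Since $\sum_j|u_j|^2=1$,
\begin{equation}\label{split}
E_0\psi=\sqrt\sigma,\qquad E_j\psi=0\quad(1\le j\le J),\qquad\sum_{j=0}^J[E_j,E_j]=\tilde S .
\end{equation}

We introduce an auxiliary variable $\theta\in\R/2\pi\Z$ and denote the mean in $\theta$ by $\operatorname{av}$. All functions of $\theta$ below are trigonometric polynomials of bounded degree. Such a function is said to lie in $\cO_k(a)$ if its coefficients do. Let
\[
Z=\sum_{j=1}^JE_je^{ij\theta},\qquad W=E_0+Z .
\]
By \eqref{split}, $\operatorname{av}[W,W]=\tilde S$, and $[W,W]\langle\pa\psi\rangle=\sigma$ does not depend on $\theta$. Hence
\begin{equation}\label{Fm}
[W,W]=\tilde S+\sum_{m\ne0}F_me^{im\theta},\qquad F_m\in\cO_2(\varrho^2),\qquad F_m\langle\pa\psi\rangle=0 .
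\end{equation}

After the substitution $\theta=\mu\psi$, Lemma \ref{lem-alg} will replace the sum in \eqref{Fm} by
\[
G=\Re\sum_{m\ne0}\frac{i}{m\mu}(D_\psi F_m)\,e^{im\theta}\in\cO_1(\varrho^2\Lambda/\mu).
\]
We correct $W$ so that the lemma can be used a second time. Set
\[
t=-\frac{G\langle\pa\psi\rangle}{2\sigma},\qquad T=\operatorname{av}(tZ),\qquad W'=tE_0-T,\qquad Q=G+[W',W]+[W,W'] .
\]
The function $t$ is real and has mean zero, and $W'\in\cO_1(\varrho\Lambda/\mu)=\cO_1(\la/\mu)$. We have
\[
\operatorname{av}[W',W]=[E_0,T]-[T,E_0]=-\operatorname{av}[W,W'],
\]
so $\operatorname{av}Q=0$. Since $T\psi=0$, we also have $Q\langle\pa\psi\rangle=G\langle\pa\psi\rangle+2t\sigma=0$. Thus
\begin{equation}\label{Qm}
Q=\sum_{m\ne0}Q_me^{im\theta},\qquad Q_m\in\cO_1(\varrho^2\Lambda/\mu),\qquad Q_m\langle\pa\psi\rangle=0 .
\end{equation}

Finally, let $\eta=1-\chi(\mu d/2)$. This smooth function has compact support in $X_\mu$ and equals $1$ on $\{d\ge4/\mu\}$. Define
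\[
E=\eta\,(W+W')\big|_{\theta=\mu\psi}.
\]
By \eqref{Dmap}, $\|E\|_j\lesssim\mu^j$.

\subsection{Estimates for the Newton error}

From now on $\theta=\mu\psi$. We treat four terms.

First, $\eta^2[W',W']$ is negligible, because $W'\in\cO_0(\la/\mu)$ after the substitution.

Second, $(1-\eta^2)\tilde S$ is negligible. It is supported in $\{d\le4/\mu\}$, where Taylor's theorem gives $|\nabla^j\tilde S|\lesssim\la^2\mu^{j-2}$.

Third, Lemma \ref{lem-alg} and \eqref{Fm} give
\[
\eta^2F_me^{im\mu\psi}\equiv\frac i{m\mu}D_\psi(\eta^2F_m)\,e^{im\mu\psi}.
\]
The terms in which $\eta^2$ is differentiated lie in $\cO_0(\varrho^2)$, and they are supported where $\varrho\le4\la/\mu$. So they are negligible. We sum over $m$ and take real parts. It follows that $\eta^2([W,W]-\tilde S)$ is equivalent to $\eta^2G$ plus a negligible form.

Fourth, Lemma \ref{lem-alg} and \eqref{Qm} give
\[
\eta^2Q_me^{im\mu\psi}\equiv\frac i{m\mu}D_\psi(\eta^2Q_m)\,e^{im\mu\psi}.
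\]
The terms in which $\eta^2$ is differentiated are negligible as before. By \eqref{Dmap}, the remaining term lies in $\cO_0(\varrho^2\Lambda^2/\mu^2)=\cO_0(\la^2/\mu^2)$ and is also negligible.

Up to negligible forms, we therefore have
\[
[E,E]\equiv\eta^2\big(\tilde S+G+[W',W]+[W,W']\big)=\eta^2\tilde S+\eta^2Q\equiv\tilde S\equiv S_1\equiv S .
\]
Let $R$ be the real part of the sum of these negligible forms. This proves Proposition \ref{prop-newton}. \qed

\section{The Nash step}\label{sec-nash}

\begin{prop}\label{prop-nash}
There is $\mu_*\ge1$, depending only on $(X,\om)$, with the following property. Let $\mu_*\le\mu\le N$, and let $E$ be a smooth vector field with $\|E\|_j\lesssim\mu^j$ for $j\le2$. Then there are a smooth real function $w$ and a smooth real form $R$ such that
\[
w\,(dd^cw)^{n-1}\equiv-[E,E]+R,
\]
\[
\|w\|_j\lesssim N^{j-2+2/n}\quad(j\le4),\qquad\|R\|_j\lesssim\mu N^{j-1}\quad(j\le2).
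\]
\end{prop}

In the proof we use the parameters
\[
\ell=(\mu N)^{-1/2},\qquad\ep=(\mu/N)^{1/2}=\mu\ell=(N\ell)^{-1}.
\]
The required bound on $R$ then reads $\|R\|_j\lesssim\ep^2N^j$.

\subsection{Freezing the vector field}

Fix finitely many holomorphic charts, and smooth functions $\rho_m\ge0$ with compact support in them, such that $\sum_m\rho_m^n=1$. Let $\beta$ be the function from Lemma \ref{lem-part}. A \emph{cell} $a$ consists of a chart $m$ and a point $x_a\in\ell\Z^{2n}$ in that chart, such that
\[
\chi_a(x)=\rho_m(x)\,\beta\big((x-x_a)/\ell\big)
\]
is not identically zero. Since $\ell\le\mu^{-1}$, for large $\mu_*$ the convex hull of $x_a$ and $\operatorname{supp}\chi_a$ lies in a fixed compact subset of the chart.

Let $P_a$ be the form with constant coefficients in the chart of $a$ that equals $[E,E]$ at $x_a$. We have $\|[E,E]\|_2\lesssim\mu^2$. Lemma \ref{lem-part} and Taylor's formula therefore give the case $j=0$ of
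\begin{equation}\label{freeze}
\Big\|\sum_a\chi_a^nP_a-[E,E]\Big\|_j\lesssim\ep^2N^j,\qquad j=0,1,2.
\end{equation}
For $j=2$, each of the two terms is separately $\lesssim\ell^{-2}=\ep^2N^2$. The case $j=1$ follows by interpolation.

We discard the cells with $E(x_a)=0$. For every other cell, choose complex linear functions $\zeta_a=(\zeta_a^1,\dots,\zeta_a^{n-1})$ of the chart coordinates whose differentials annihilate $E(x_a)$ and are orthonormal for the Euclidean metric of the chart. Then
\begin{equation}\label{Pa}
P_a=\tau_a\bigwedge_{k=1}^{n-1}i\,d\zeta_a^k\wedge d\bar\zeta_a^k,\qquad\tau_a\asymp|E(x_a)|^2 .
\end{equation}

\subsection{The Nash perturbation}

The support of each $\chi_a$ meets a bounded number of the other supports. We can thus assign colors $c(a)$ from a fixed finite set of positive integers, so that distinct cells with intersecting supports have different colors. Put $N_a=\Gamma^{c(a)}N$, where $\Gamma$ is a large constant to be fixed below.

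Let $v_1,\dots,v_{n-1}$ be the standard basis of $\Z^{n-1}$. Set $v_n=-(v_1+\dots+v_{n-1})$ and $v_{-k}=-v_k$. For $k\in\mathcal K=\{\pm1,\dots,\pm n\}$ define the pluriharmonic phases
\[
\Phi_{a,k}=2N_a\Re(v_k\cdot\zeta_a),\qquad\text{so that}\quad\pa\Phi_{a,k}=N_a\,v_k\cdot d\zeta_a .
\]
Let
\[
\gamma_n=\sum\det(v_{k_1},\dots,v_{k_{n-1}})^2,
\]
where the sum runs over all $(k_0,\dots,k_{n-1})\in\mathcal K^n$ with $\sum_rv_{k_r}=0$. The tuple $(n,1,\dots,n-1)$ shows that $\gamma_n>0$. We define $b_a>0$ and the real function $w$ by
\begin{equation}\label{defw}
\gamma_n\,b_a^n\,N_a^{2n-2}=\tau_a,\qquad w=-\sum_ab_a\chi_a\sum_{k\in\mathcal K}e^{i\Phi_{a,k}} .
\end{equation}
Since $b_a\lesssim N^{-2+2/n}$ and $\ell^{-1}\le N$, the bounds on $w$ in Proposition \ref{prop-nash} hold.

For a pluriharmonic function $\Phi$ and a smooth function $\chi$ we have $dd^c(\chi e^{i\Phi})=e^{i\Phi}\Theta$, where
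\begin{equation}\label{Theta}
\Theta=-\chi\,i\pa\Phi\wedge\db\Phi-\pa\Phi\wedge\db\chi-\pa\chi\wedge\db\Phi+dd^c\chi .
\end{equation}
Consider tuples $I=((a_0,k_0),\dots,(a_{n-1},k_{n-1}))$ for which $K_I=\bigcap_r\operatorname{supp}\chi_{a_r}$ is not empty. Write $\Phi_r=\Phi_{a_r,k_r}$, and let $\Theta_r$ be the form \eqref{Theta} built from $\chi_{a_r}$ and $\Phi_r$. Put $\Phi_I=\sum_r\Phi_r$ and $b_I=\prod_rb_{a_r}$. Then
\begin{equation}\label{expand}
w\,(dd^cw)^{n-1}=\sum_Ie^{i\Phi_I}F_I,\qquad F_I=(-1)^nb_I\,\chi_{a_0}\bigwedge_{r=1}^{n-1}\Theta_r .
\end{equation}
Each form $e^{i\Phi_r}\Theta_r$ is $\pa$-closed and $\db$-closed, so
\begin{equation}\label{ddcFI}
e^{-i\Phi_I}dd^c(e^{i\Phi_I}F_I)=(-1)^nb_I\bigwedge_{r=0}^{n-1}\Theta_r .
\end{equation}

Every point lies in a bounded number of the sets $K_I$. We use the notation \eqref{classO} with $K=K_I$. With $m_I=\max_r|E(x_{a_r})|$, we have
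\begin{equation}\label{bI}
0<m_I\lesssim1,\qquad b_I\lesssim m_I^2N^{2-2n},\qquad F_I\in\cO(1).
\end{equation}

\begin{lem}\label{lem-wedge}
Let $\mathcal J\subset\{0,\dots,n-1\}$ have $k\ge1$ elements, and let $\vartheta\ge0$. If $\bigwedge_{r\in\mathcal J}\pa\Phi_r\in\cO(\vartheta N^k)$, then
\[
\bigwedge_{r\in\mathcal J}\Theta_r\in\cO\big((\vartheta+\ep)^2N^{2k}\big).
\]
\end{lem}

\begin{proof}
Expand the product using \eqref{Theta}. In each term, every $r\in\mathcal J$ contributes one $\pa$ and one $\db$. Each of these acts either on $\Phi_r$, at the cost $N$, or on $\chi_{a_r}$, at the cost $\ell^{-1}=\ep N$.

If all $k$ operators $\pa$ act on phases, the term contains the factor $\bigwedge_{r\in\mathcal J}\pa\Phi_r$, and together they cost $\vartheta N^k$. Otherwise they cost at most $\ep N^k$. Since the phases are real, the same alternative holds for the $k$ operators $\db$.
\end{proof}

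\subsection{Estimates for the oscillation error}

Call $I$ \emph{resonant} if $\sum_{r:\,a_r=a}v_{k_r}=0$ for every cell $a$ occurring in $I$. In that case $\Phi_I=0$. We divide the sum \eqref{expand} into three parts.

\medskip
\noindent\textbf{Case 1. Non-resonant tuples.}
The part of $\Phi_I$ that comes from a cell $a$ is $2N_a\Re(v\cdot\zeta_a)$, with a bounded integer vector $v$. If $v\neq0$, its gradient has length comparable to $N_a$, with constants independent of $\Gamma$. The distinct cells in $I$ have different colors. We fix $\Gamma$ so large that the nonzero part of highest color dominates the sum of the others. Then
\[
|\pa\Phi_I|\gtrsim N\ \text{ on }K_I,\qquad\pa\Phi_I\in\cO(N).
\]

We claim that
\begin{equation}\label{smalldet}
\bigwedge_{r=0}^{n-1}\pa\Phi_r\in\cO(\ep\,m_I^{-1}N^n).
\end{equation}
Choose a cell $a_*$ in $I$ with $|E(x_{a_*})|=m_I$. Let $e$ be the constant vector field in its chart that equals $E(x_{a_*})$. On $K_I$ we have $|e|\asymp m_I$ and $|e-E|\lesssim\mu\ell=\ep$. The function $\pa\Phi_r(E)$ vanishes at $x_{a_r}$ and has gradient $\lesssim N\mu$. Hence $|\pa\Phi_r(e)|\lesssim\ep N$ on $K_I$, for every $r$.

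Now evaluate the $(n,0)$-form in \eqref{smalldet} on an orthonormal basis that contains $e/|e|$. One column of the resulting determinant is $O(\ep N/m_I)$, and the others are $O(N)$. This proves the bound without derivatives. The derivatives of order $j\ge1$ are $O(N^n)$. This suffices, because $\ep\,m_I^{-1}\ell^{-j}\gtrsim\mu\ge1$. So \eqref{smalldet} holds.

We apply Lemma \ref{lem-wedge} with $\vartheta=\ep/m_I$. Together with \eqref{ddcFI} and \eqref{bI}, it gives
\[
e^{-i\Phi_I}dd^c(e^{i\Phi_I}F_I)\in\cO\big(m_I^2N^{2-2n}\cdot\ep^2m_I^{-2}N^{2n}\big)=\cO(\ep^2N^2).
\]
The factor $m_I$ has cancelled, so this bound is uniform near the zeros of $E$. By Lemma \ref{lem-osc}, $e^{i\Phi_I}F_I$ is equivalent to a form supported in $K_I$ whose $C^j$ norm is $\lesssim\ep^2N^j$.

\medskip
\noindent\textbf{Case 2. Resonant tuples with at least two distinct cells.}
Choose a cell $a\ne a_0$ in $I$, and let $\mathcal J=\{r:a_r=a\}\subset\{1,\dots,n-1\}$. Resonance gives $\sum_{r\in\mathcal J}\pa\Phi_r=0$, so $\bigwedge_{r\in\mathcal J}\pa\Phi_r=0$. Lemma \ref{lem-wedge} with $\vartheta=0$ and \eqref{bI} show that $F_I\in\cO(\ep^2)$.

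\medskip
\noindent\textbf{Case 3. Resonant tuples with a single cell $a$.}
Expand $F_I$ by \eqref{Theta}. The terms with at least two derivatives on cutoffs lie in $\cO(\ep^2)$. The terms with exactly one such derivative have odd degree $2n-3$ in the phases. They cancel when we pair $(k_0,\dots,k_{n-1})$ with $(-k_0,\dots,-k_{n-1})$. The remaining term is
\[
-b_a^n\chi_a^n\bigwedge_{r=1}^{n-1}i\pa\Phi_r\wedge\db\Phi_r
=-b_a^n\chi_a^nN_a^{2n-2}\det(v_{k_1},\dots,v_{k_{n-1}})^2\bigwedge_{k=1}^{n-1}i\,d\zeta_a^k\wedge d\bar\zeta_a^k .
\]
By \eqref{Pa} and \eqref{defw}, its sum over the resonant tuples of the cell $a$ is $-\chi_a^nP_a$.

\medskip
The three cases show that $w(dd^cw)^{n-1}$ is equivalent to $-\sum_a\chi_a^nP_a$ plus a form with $C^j$ norm $\lesssim\ep^2N^j$. We combine this with \eqref{freeze} and take real parts. This proves Proposition \ref{prop-nash}. \qed

\subsection{The new error and the proof of Proposition \ref{prop-main}}

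Increase $\la_*$ so that $\la_*\ge\mu_*$. The implicit constants below depend only on $X,\om,\Omega,\kappa$ and $L$. In particular they do not depend on $A$ or $M$. Put
\[
\mu=M^{1/2}\la_q,\qquad N=\la_{q+1},\qquad\bar H=MH_q .
\]
By \eqref{param} and $n\ge2$,
\[
(\la_q/\mu)^2=M^{-1},\qquad\mu/N=M^{-n/2}\le M^{-1},\qquad\bar H^n=\delta_qN^2 .
\]
Apply Proposition \ref{prop-newton} to $\delta_q^{-1}S_q$, and then Proposition \ref{prop-nash} to the resulting vector field. Multiply the function obtained by $\delta_q^{1/n}$, and call the product $w$. Then
\begin{equation}\label{RO}
w(dd^cw)^{n-1}\equiv-S_q+R_O,\qquad\|R_O\|_j\lesssim\frac{\delta_q}MN^j\quad(j\le2),\qquad\|w\|_j\lesssim\bar HN^{j-2}\quad(j\le4).
\end{equation}

Set $\vp_{q+1}=\vp_q+w+c$. Here $c=0$ if $\kappa=0$. Otherwise $c$ is the constant for which $\int_Xe^{\kappa\vp_{q+1}}\Omega=\int_Xe^{\kappa\vp_q}\Omega$. In both cases $|c|\le\|w\|_0$.

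\emph{The mixed terms.} The binomial formula gives
\[
\om_{\vp_{q+1}}^n-\om_{\vp_q}^n=dd^c\big(w(dd^cw)^{n-1}+R_L\big),\qquad
R_L=w\sum_{k=1}^{n-1}\binom nk(dd^cw)^{k-1}\wedge\om_{\vp_q}^{n-k}.
\]
By \eqref{ind} and \eqref{RO}, for $j\le2$,
\[
\|R_L\|_j\lesssim N^{j-2}\sum_{k=1}^{n-1}\bar H^kH_q^{n-k}\lesssim N^{j-2}\frac{\bar H^n}M=\frac{\delta_q}MN^j .
\]

\emph{The right side.} The form $\Xi=(e^{\kappa\vp_q}-e^{\kappa\vp_{q+1}})\Omega$ has integral zero. Since $H_q\ge H_0\ge\delta_0\ge\max\{1,\delta_q\}$,
\[
\|w\|_0\lesssim\frac{\delta_q}{\bar H^{n-1}}\le\frac{\delta_q}{MH_q}\le1 .
\]
By \eqref{poisson} we also have $\|\vp_q\|_1\lesssim H_q$. It follows that
\[
\|\Xi\|_0\lesssim\frac{\delta_q}M,\qquad\|\Xi\|_1\lesssim\|w\|_1+H_q\|w\|_0\lesssim\frac{\delta_q}MN .
\]
Solve $dd^cu\wedge\om^{n-1}=\Xi$ with $\int_Xu\,\om^n=0$, and put $R_\kappa=u\,\om^{n-1}$. By \eqref{poisson}, $\|R_\kappa\|_j\lesssim\delta_qM^{-1}N^j$ for $j\le2$.

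\emph{Conclusion.} With $S_{q+1}=R_O+R_L+R_\kappa$, equation \eqref{relax} holds at stage $q+1$. We have found a constant $C_1\ge1$ such that, for $j\le2$,
\[
\|S_{q+1}\|_j\le C_1\frac{\delta_q}MN^j,\qquad\|\om_{\vp_{q+1}}\|_j\le C_1MH_qN^j,\qquad\|\vp_{q+1}-\vp_q\|_j\le C_1MH_qN^{j-2}.
\]
The choice $A=C_1^n$ gives \eqref{ind} at stage $q+1$, and \eqref{incr}. \qed

\section{The proof of the rigidity theorem}

Let $\vp\in C^{1,\alpha}$ be a very weak solution, and fix $a$ with $\frac n{n+1}<a<\alpha$. The mollifications $\vp_j$ of $\vp$ converge to $\vp$ in $C^{1,a}$. Since $n(1-a)<a$, we may take $\gamma=a$ in \eqref{cont}. We apply that estimate to $\vp_j$ and $\vp_l$ and let $l\to\infty$. For every smooth $u$ this gives
\[
\Big|\int_Xu\,(\om_{\vp_j}^n-e^{\kappa\vp}\Omega)\Big|\le C_\vp\,\|u\|_a\,\|\vp_j-\vp\|_{1+a}.
\]
Consequently, if smooth functions $u_j$ are bounded in $C^a$ and converge uniformly to $u$, then
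\begin{equation}\label{chain}
\int_Xu_j\,\om_{\vp_j}^n\longrightarrow\int_Xu\,e^{\kappa\vp}\Omega .
\end{equation}

\subsection{The Futaki invariant}

Assume that $\kappa=-1$ and $-dd^c\log\Omega=\om$. Let $Y$ be a holomorphic vector field. Define $\dv_\Omega Y$ by $d(\iota_Y\Omega)=(\dv_\Omega Y)\Omega$, and for a real $C^1$ function $v$ put
\[
h_v=Yv-\dv_\Omega Y .
\]
If $\Omega=e^f\om^n$, then $f$ is a Ricci potential of $\om$, and $\int_Xh_0\,\om^n=-\int_X(Yf)\,\om^n$. Up to a nonzero constant factor, this is the Futaki invariant of $Y$.

It is classical \cite{FM} that $\int_Xh_v\,\om_v^n$ does not depend on the smooth function $v$. We recall the argument, which does not use positivity of $\om_v$. Locally $\Omega=e^{-u}dV$ and $\om=dd^cu$, where $dV$ is the Euclidean volume form. So $h_v=Y(u+v)-\sum_k\pa_kY^k$, and $i\db h_v=\iota_Y\om_v$. The derivative of the integral in the direction $\dot v$ is therefore
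\[
\int_X(Y\dot v)\,\om_v^n+n\int_Xh_v\,dd^c\dot v\wedge\om_v^{n-1}
=\int_X\Big((Y\dot v)\,\om_v^n+n\,\iota_Y\om_v\wedge\pa\dot v\wedge\om_v^{n-1}\Big).
\]
The last integrand is $\iota_Y(\pa\dot v\wedge\om_v^n)$, which vanishes for reasons of degree.

Now apply \eqref{chain} with $u_j=h_{\vp_j}$. We obtain
\[
\int_Xh_0\,\om^n=\lim_{j\to\infty}\int_Xh_{\vp_j}\,\om_{\vp_j}^n=\int_Xh_\vp\,e^{-\vp}\Omega=-\int_Xd\big(e^{-\vp}\iota_Y\Omega\big)=0 .
\]
This proves Theorem \ref{thm-rigid}(a). \qed

\subsection{The \texorpdfstring{$C^1$}{C1} closure of the set of solutions}

Write $\om_{\vp_*}=dd^cu_k$ on the sets $U_k$ of an open cover. The forms $\pa(u_k-u_l)$ are holomorphic and closed. As in \cite{Don}, we glue the holomorphic cotangent bundles of the $U_k$ by translation along these forms. The result is a complex manifold $\mathcal Y$ of dimension $2n$, on which the holomorphic form $\varpi=\sum_jdp_j\wedge dz_j$ is globally defined.

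A real $C^1$ function $v$ on $X$ defines a section $s_v:X\to\mathcal Y$, given locally by $p=\pa(u_k+v)$. For smooth $v$,
\[
s_v^*\varpi=\db\pa(u_k+v)=i\,\om_{\vp_*+v}.
\]
In particular, the $(2n,0)$-form $\varpi^n$ restricts to a nowhere vanishing form on $s_0(X)$. Such a form vanishes on every real $2n$-plane that contains a complex line. Hence $s_0(X)$ is totally real.

Let $G$ be holomorphic in a neighborhood of $s_0(X)$. The form $G\varpi^n$ is closed. If $v$ is smooth and $\|v\|_1$ is small, the homotopy $s_{tv}$, $0\le t\le1$, stays in a fixed compact subset of this neighborhood. Stokes' theorem then gives
\[
\int_XG(s_v)\,\om_{\vp_*+v}^n=\int_XG(s_0)\,\om_{\vp_*}^n .
\]
Let $\vp$ be a very weak $C^{1,\alpha}$ solution that is sufficiently close to $\vp_*$ in $C^1$. We take $v=\vp_j-\vp_*$. The functions $G(s_v)$ are bounded in $C^a$, so \eqref{chain} yields
\[
\int_XG(s_{\vp-\vp_*})\,e^{\kappa\vp}\Omega=\int_XG(s_0)\,\om_{\vp_*}^n .
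\]
The left side is continuous in $\vp$ with respect to the $C^1$ norm. Letting $\vp\to\vp_*$, we find
\begin{equation}\label{moments}
\int_XG(s_0)\,\big(e^{\kappa\vp_*}\Omega-\om_{\vp_*}^n\big)=0 .
\end{equation}

By a theorem of Range and Siu \cite{RS}, every continuous function on a compact smooth totally real submanifold of a complex manifold is a uniform limit of functions holomorphic in neighborhoods of the submanifold. So the functions $G(s_0)$ are dense in $C^0(X,\C)$. By \eqref{moments}, $\om_{\vp_*}^n=e^{\kappa\vp_*}\Omega$. This proves Theorem \ref{thm-rigid}(b). \qed

\appendix
\section{Standard tools}\label{app}

We mollify functions and forms by using a partition of unity and convolving the coefficients, in holomorphic charts, with an even kernel. This preserves bidegree and reality. For $0<\ell\le1$, $0\le t\le s\le2$ and integers $j\ge0$, the mollification $u_\ell$ at scale $\ell$ satisfies the usual estimates (see, for example, \cite{CDS})
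\begin{equation}\label{moll}
\|u-u_\ell\|_t\lesssim\ell^{s-t}\|u\|_s,\qquad\|u_\ell\|_j\lesssim\ell^{-\max\{j-s,0\}}\|u\|_s .
\end{equation}

If $\Xi$ is a smooth top degree form with integral zero, the equation $dd^cu\wedge\om^{n-1}=\Xi$ has a unique smooth solution with $\int_Xu\,\om^n=0$. The $W^{2,p}$ and Schauder estimates give
\begin{equation}\label{poisson}
\|u\|_1\lesssim\|\Xi\|_0,\qquad\|u\|_2\lesssim\|\Xi\|_1 .
\end{equation}

The Nash step needs a partition of unity by $n$-th powers that reproduces affine functions.

\begin{lem}\label{lem-part}
There is a nonnegative $\beta\in C_c^\infty(\R^{2n})$ such that, for all $y$,
\[
\sum_{k\in\Z^{2n}}\beta(y-k)^n=1,\qquad\sum_{k\in\Z^{2n}}(y-k)\,\beta(y-k)^n=0 .
\]
\end{lem}

\begin{proof}
By taking tensor products, it suffices to work on $\R$. Let $\beta_0\ge0$ be smooth and positive exactly on $(-2,2)$. For fixed $y$, the function
\[
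t\longmapsto\sum_{k\in\Z}(y-k)\,\beta_0(y-k)^ne^{t(y-k)}
\]
has positive derivative. It tends to $\pm\infty$ as $t\to\pm\infty$, because $y-k$ takes values in both $(0,2)$ and $(-2,0)$. Its unique zero $t(y)$ is therefore smooth and $1$-periodic. The positive function $\mathcal Z(y)=\sum_k\beta_0(y-k)^ne^{t(y)(y-k)}$ is smooth and $1$-periodic as well. Then $\beta(y)=\beta_0(y)\,e^{t(y)y/n}\,\mathcal Z(y)^{-1/n}$ has the required properties.
\end{proof}

\end{document}
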